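\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem*{MT1}{Main Theorem 1}
\newtheorem*{MT2}{Main Theorem 2}
\newtheorem*{MAE}{Main A priori Estimates}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}

\begin{document}
\title[Small data collapse in AdS]{A Small Data Regime for Scalar Field Collapse in Anti-de Sitter Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the spherically symmetric Einstein--massless scalar field system in $3+1$ dimensions with reflecting boundary conditions, we construct smooth data arbitrarily close to anti-de Sitter space whose evolution contains a trapped sphere. This proves the AdS instability conjecture for the model of Bizo\'n and Rostworowski, with smallness measured in norms strictly stronger than the scale invariant ones.

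Our data of size $\varepsilon$ collapse within time $O(\varepsilon^{-2})$, and we show that this time scale is optimal. The data are trains of short pulses, each blueshifted by the wider pulses ahead of it.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns spherically symmetric solutions of
\begin{equation}\label{ESF}
\mathrm{Ric}(g)+3g=2\,d\phi\otimes d\phi,\qquad \Box_g\phi=0
\end{equation}
in $3+1$ dimensions. For $0\le x<\frac\pi2$ we write
\[
g=\frac1{\cos^2x}\Big(\frac{-c^2dt^2+dx^2}{A}+\sin^2x\,g_{\mathbb S^2}\Big),\qquad r=\tan x,\qquad \mu=\frac{\cos^3x}{\sin x}.
\]
In these coordinates the system reads (see \cite{BR}, where $c=Ae^{-\delta}$)
\begin{gather}
\phi_t=c\,\Pi,\qquad (r^2\Pi)_t=(c\,r^2\phi_x)_x,\qquad P:=r^2(\phi_x^2+\Pi^2),\label{wave}\\
A=1-\mu M,\qquad M_x=AP,\qquad M|_{x=0}=0,\qquad c_x=-\frac cA\,\mu'M.\label{constraints}
\end{gather}
At conformal infinity $x=\frac\pi2$ we impose the reflecting condition $\phi=O(r^{-3})$. Unless stated otherwise, $t$ is the \emph{boundary time}, fixed by $c(t,\frac\pi2)=1$. The free data are $(\phi,\Pi)|_{t=0}$, and zero data give anti-de Sitter space (AdS).

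\subsection{Earlier Results}
Without cosmological constant, spherically symmetric data which are small in a scale invariant norm of bounded variation disperse \cite{Ch93}. In AdS, waves are reflected at infinity and return. Dafermos and Holzegel \cite{DH} conjectured, for the vacuum equations, that arbitrarily small perturbations of AdS can therefore create black holes. Bizo\'n and Rostworowski \cite{BR} studied the question numerically for \eqref{wave}--\eqref{constraints} and found that perturbations of size $\varepsilon$ become unstable on the time scale $\varepsilon^{-2}$. Their model has since been the main testing ground for the conjecture. For local well-posedness see \cite{HS}. Numerically there are also small time-periodic solutions \cite{MR}. The formal computation in \cite{DFLY} shows that focusing and defocusing of a shell are exchanged when its profile is reversed.

Moschidis proved the conjecture for null dust with an inner mirror \cite{M1}, and for massless Vlasov matter \cite{M2}, with data small in scale invariant norms. As he explains in \cite{M2}, the conjecture leaves the norm open, the minimal requirement being that AdS is Cauchy stable in it. He has also announced in lectures a result for a scalar field (conformally coupled, to our recollection). We know of no written account of it, nor of any proof for \eqref{ESF}. Recent discussions of the conjecture can be found in \cite{CS,KM}.

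Our starting point is the work of Wang and Yu \cite{WY}. They carried Christodoulou's short pulse ansatz \cite{Ch09}, and the relaxed propagation estimates of Klainerman and Rodnianski \cite{KR}, over to wave equations with null forms. They first propagate a bound which is deliberately weaker than what the data satisfy. Afterwards they recover the sharp information that the pulse stays confined and leaves a small wake. We apply this scheme to many pulses of different widths at once, through many reflections.

\subsection{Main Results}
For $1\le p\le2$ let
\[
\|(\phi,\Pi)\|_p=\|(\phi+r\phi_x)_x\|_{L^p(0,\frac\pi2)}+\|\Pi+r\Pi_x\|_{L^p(0,\frac\pi2)} .
\]
This is a norm of type $W^{2,p}\times W^{1,p}$. It is scale invariant at the centre for $p=1$ and subcritical for $p>1$. The scale invariant Sobolev space is $H^{3/2}\times H^{1/2}$. \emph{Regular} data and solutions are defined in Section \ref{sec:reduction}. All data in $C_c^\infty(0,\frac\pi2)$ are regular and launch a unique regular solution. A sphere is \emph{trapped} if both its future null expansions are negative.

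\begin{MT1}
There are $\alpha,C>0$ such that for every integer $N\ge2$ there exist data $\phi_0,\Pi_0\in C_c^\infty(\frac12,1)$ with the following properties.
\begin{enumerate}
\item $\|(\phi_0,\Pi_0)\|_{C^{1,\alpha}\times C^{0,\alpha}}\le CN^{-1/2}$. Moreover, for $1\le p<\frac1{1-\alpha}$ and $s<\frac32+\alpha$,
\[
\|(\phi_0,\Pi_0)\|_p\le C_pN^{-1/2},\qquad \|(\phi_0,\Pi_0)\|_{H^s\times H^{s-1}}\le C_sN^{-1/2}.
\]
\item The solution is regular on $[0,T_N]$, where $C^{-1}N\le T_N\le CN$. The data induced on a compact ball in $\{t=T_N\}$ have a future Cauchy development containing a trapped sphere.
\end{enumerate}
\end{MT1}

The second theorem gives Cauchy stability in the norms $\|\cdot\|_p$, $p>1$, and shows that the collapse cannot be faster.

\begin{MT2}
Let $1<p\le2$. There is $C_p$ such that regular data with $\|(\phi_0,\Pi_0)\|_p\le\varepsilon\le C_p^{-1}$ have a regular solution for $0\le t\le C_p^{-1}\varepsilon^{-2}$. On this interval $\|(\phi,\Pi)\|_p\le C_p\varepsilon$ and $A\ge\frac12$, so no sphere of symmetry is trapped.
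\end{MT2}

\begin{remark}
The exponent $\alpha$ is small. We do not obtain collapse from data small in $H^2\times H^1$ or in $C^\infty$, and we make no claim about generic data.
\end{remark}

\subsection{Comments on the Proof}
The following discussion is heuristic. Send in pulses of widths $\delta=2^{-k}$, the widest first. On its way to the centre a narrow pulse encloses the wider ones, whose mass blueshifts it. On its way out it encloses only their wake. If the wake is small, the blueshift is not undone, and it accumulates from one passage to the next. The use of a hierarchy of scales to feed a last, narrowest beam is due to Moschidis \cite{M2}, and the blueshift as a source of instability goes back to \cite{Ch99}.

The difficulty with a scalar field is that each pulse interacts with itself at the centre, and this can destroy its shape before the cascade ends. We give the pulses heights $\lambda\delta^\alpha$ with $\alpha$ small. The blueshift then collects contributions from about $\alpha^{-1}$ scales, while the self-interaction sees only one. A small H\"older exponent plays the same role in Elgindi's work on the Euler equations \cite{E} and in the dyadic construction of \cite{CMZ}. Let $J(\delta)$ be the sum over all passages of the squared height at scale $\delta$. It bounds all errors at that scale, and it also measures the blueshift which that scale produces. This leads to a Riccati inequality in the variable $\log\frac1\delta$, which bounds $J$ by $O(\alpha)$ uniformly in the number of passages.

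\begin{itemize}
\item Step 1. We rewrite the system, including both boundary conditions, as one transport equation on a circle (Section \ref{sec:prelim}).
\item Step 2. We propagate a relaxed bound, recover the smallness of the wake, and prove the Riccati inequality (Sections \ref{sec:data} and \ref{sec:apriori}).
\item Step 3. We tune $\lambda$ so that the end of the train reaches height $\sqrt\alpha$ in the $N$-th passage. A taller pulse placed behind the train then collapses (Section \ref{sec:collapse}).
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Reduction to a Transport Equation}\label{sec:reduction}
Let $d=d(x)=\operatorname{dist}(x,\pi\mathbb Z)$. Let $\cX$ be the space of $H\in C^{1,1}(\mathbb R)$ with
\[
H(x+\pi)=-H(x),\qquad \int_0^\pi H\cos=\int_0^\pi H\sin=0 .
\]
Lebesgue norms are taken over an interval of length $\pi$ unless indicated. For $H\in\cX$ put
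\begin{equation}\label{defZ}
\phi=\frac1{2\sin x}\int_{-x}^xH\cos,\qquad \chi=\frac1{2\cos x}\int_{-x}^xH\sin,\qquad Z=H-\phi+\chi .
\end{equation}
Each integral vanishes where its denominator does. Hence $H\mapsto(\phi,\chi,Z)$ is bounded in each of the norms $C^0$, $C^1$, $C^{1,1}$. Denote even and odd parts by $e$ and $o$, and set $\Pi=\chi_x/r^2$. Differentiating \eqref{defZ} gives
\begin{equation}\label{parts}
H_e=\phi+r\phi_x,\qquad H_o=r\Pi-\chi,\qquad Z_e=r\phi_x,\qquad Z_o=r\Pi=\chi_x/r .
\end{equation}
Thus $H$ is an AdS version of Christodoulou's variable $\partial_r(r\phi)$ from \cite{Ch86}. We have $\|(\phi,\Pi)\|_p\approx\|H_x\|_{L^p}$ and $P=\frac12(Z(x)^2+Z(-x)^2)$. The function $Z$ vanishes on $\frac\pi2\mathbb Z$, so $\phi=O(r^{-3})$. We call the data $(\phi,\Pi)$ \emph{regular} if they come from some $H\in\cX$. By \eqref{parts} with $\chi=\int_0^xr^2\Pi$, this includes all data in $C_c^\infty(0,\frac\pi2)$.

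From \eqref{defZ}, the orthogonality conditions and \eqref{parts} we read off
\begin{align}
|Z(x)|&\lesssim\frac1{|x|}\int_{-|x|}^{|x|}|H(x)-H(x')|\,dx' &&(|x|\le\tfrac\pi4),\label{Znear}\\
|Z(x)|&\lesssim|H(x)|+\|H\|_{L^1}+\frac1{\pi-2|x|}\int_{|x|}^{\pi-|x|}|H| &&(\tfrac\pi{12}\le|x|<\tfrac\pi2),\label{Zfar}\\
|(Z-H)_x|&=|rZ_o-Z_e/r|\le\frac{\sqrt P}{|\sin x\cos x|}.\label{ZH}
\end{align}

Define $M,A,c$ on $[0,\frac\pi2]$ by \eqref{constraints}. Since $M_x+\mu PM=P$ and $A_x=-\mu'M-\mu PA$ with $\mu'\le0$,
\begin{equation}\label{basic}
0\le M\le\int_0^xP,\qquad e^{-\int_0^x\mu P}\le A\le1,\qquad c_x\ge0,\qquad c_{xx}=-\frac cA(\mu''M+\mu'P).
\end{equation}
We extend $M,A,c$ as even $\pi$-periodic functions and set
\[
G=c_{xx}Z+c_x(Z-H)_x,\qquad\text{so that}\qquad (c_xZ)_x=G+c_xH_x .
\]
Since $|\mu'|\lesssim d^{-2}\cos^2x$ and $|\mu''|\lesssim d^{-3}$, \eqref{ZH} and \eqref{basic} give
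\begin{equation}\label{coeff}
|c_x|\lesssim\frac cA\frac M{d^2},\qquad |c_{xx}|\lesssim\frac cA\Big(\frac M{d^3}+\frac P{d^2}\Big),\qquad |G|\lesssim\frac cA\Big(\frac M{d^3}+\frac P{d^2}\Big)\sqrt P .
\end{equation}

Our main equation is
\begin{equation}\label{main}
H_t=\mathcal F(H):=cH_x+c_xZ .
\end{equation}
By \eqref{parts}, $\cos x\,\partial_xH_o=(\cos x\,Z_o)_x$ and $\sin x\,\partial_xH_e=(\sin x\,Z_e)_x$. Therefore
\begin{equation}\label{div}
\cos x\,\mathcal F_e=(c\cos x\,Z_o)_x,\qquad \sin x\,\mathcal F_o=(c\sin x\,Z_e)_x .
\end{equation}
So $\mathcal F(H)$ is orthogonal to $\cos$ and $\sin$. Integrating \eqref{div} shows that \eqref{main} is equivalent to $\phi_t=c\Pi$, $\chi_t=cr^2\phi_x$, that is, to \eqref{wave}.

A \emph{regular solution} is a solution of \eqref{main} which is continuous in time with values in $C^1$ and locally bounded in $\cX$. For such a solution, $Y=M_t-2cAZ_eZ_o$ vanishes at $x=0$ and satisfies $Y_x=-\mu PY$. Hence $Y=0$, which is the remaining Einstein constraint. In particular $M_\infty=M(t,\frac\pi2)$ is conserved.

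The characteristics of \eqref{main}, which we call \emph{rays}, are the radial light rays continued by reflection at the centre $\pi\mathbb Z$ and at infinity $\frac\pi2+\pi\mathbb Z$. We write
\[
\partial_tX=-c(t,X),\qquad X(0,y)=1+y,\qquad \kappa=\partial_yX,\qquad W=\kappa^2H_x(t,X).
\]
Then
\begin{equation}\label{rays}
\partial_t\log\kappa=-c_x,\qquad \partial_t\big(H(t,X)\big)=c_xZ,\qquad \partial_tW=\kappa^2G .
\end{equation}
The last identity follows by differentiating the second in $y$. A change of time variable multiplies $c$ by a function of $t$ and preserves \eqref{basic}--\eqref{rays}.

\subsection{Local Existence and Cauchy Stability}

\begin{lemma}\label{lwp}
Each $H_0\in\cX$ launches a unique regular solution, for a time depending only on $\|H_0\|_{C^1}$. On a bounded time interval, a bound in $C^1$ implies a bound in $C^{1,1}$. The solution depends continuously in $C^1$ on $H_0\in\cX$, on every compact interval of existence.
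\end{lemma}
\begin{proof}
Let $\|H\|_{C^1}\le B$. As $Z(0)=0$, on $[0,\frac\pi2]$ we have $P=x^2\tilde P$ and $M=x^3\tilde M$. Here $\tilde P,\tilde M$ are bounded by $C_B$ and have Lipschitz constants at most $C_B(1+\|H\|_{C^{1,1}})$. The functions $x\mu$, $x^2\mu'$, $x^3\mu''$ are smooth, and $c_x$ vanishes at both endpoints. So \eqref{basic} gives
\[
\|c\|_{C^2}+\|c_xZ\|_{C^1}\le C_B,\qquad \|c_xZ\|_{C^{1,1}}\le C_B(1+\|H\|_{C^{1,1}}).
\]
For two such functions $H^1,H^2$ we have $|P^1-P^2|\le C_Bx\|H^1-H^2\|_{C^0}$, and hence $|M^1-M^2|\le C_Bx^2\|H^1-H^2\|_{C^0}$. Thus $H\mapsto(c,c_x,Z)$ is Lipschitz in $C^0$ on such sets.

Let $\mathcal P$ be the orthogonal projection which removes the $\cos$ and $\sin$ components. Iterate $H^{k+1}_t=c^kH^{k+1}_x+c^k_xZ^k$, with coefficients computed from $\mathcal PH^k$, and integrate along characteristics. For a time depending on $\|H_0\|_{C^1}$, the iterates are bounded in $C^1$ and in $C^{1,1}$, and are Cauchy in $C^0$. By interpolation they converge in $C^1$. The limit solves $H_t=\mathcal F(\mathcal PH)+c\,(H-\mathcal PH)_x$. By \eqref{div}, $H-\mathcal PH$ then solves a homogeneous linear ODE in a two-dimensional space, so it vanishes. The other assertions follow from the same bounds, Gronwall's inequality and interpolation.
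\end{proof}

In the next two statements $1<p\le2$, $\beta=1-\frac1p$, and constants may depend on $p$.

\begin{lemma}\label{Lp}
(a) If a regular solution satisfies $\|H_x\|_{L^p}\le E$ on $[0,T]$, then $\|H(t)\|_{C^1}\le C(E,T)\|H_0\|_{C^1}$ there.

(b) There is $\varepsilon_p>0$ with the following property. Let $\|H_0'\|_{L^p}\le E$ and $L>0$, and suppose that $E^2(L+L^{2\beta})\le\varepsilon_p$ and $M_\infty\le\varepsilon_p\min(L,1)$. Then the solution is regular on $[0,L]$, and there $\|H_x\|_{L^p}\lesssim E$, $A\ge\frac12$, $c\ge\frac12$ and $\frac12\le\kappa\le2$.
\end{lemma}
\begin{proof}
Let $\mathcal M$ be the Hardy--Littlewood maximal operator. Suppose $\|H_x\|_{L^p}\lesssim E$. By \eqref{Znear}, \eqref{Zfar} and antiperiodicity, $\sqrt P\lesssim\min(Ed^\beta,d\,\mathcal MH_x)$, and so $M\lesssim E^2d^{1+2\beta}$. By \eqref{coeff},
\begin{equation}\label{Lpcoeff}
|c_x|\lesssim\frac cAE^2d^{2\beta-1},\qquad |G|\lesssim\frac cAE^2d^{2\beta-1}\mathcal MH_x .
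\end{equation}
Along a ray $c\,dt=|dx|$ and $c\le1$. So $\int c\,d^{2\beta-1}dt\lesssim L+L^{2\beta}$ over any time interval of length $L$.

In case (a), $A\ge e^{-CE^2}$ by \eqref{basic}. By \eqref{rays} and \eqref{Lpcoeff}, $\log\kappa$ is bounded, and $\sup|W|$ at most doubles on intervals whose length depends only on $E$ and $T$.

In case (b), let $W^*(y)=\sup_{t'\le t}|W(t',y)|$, and assume $\|W^*\|_{L^p}\le2E$ and $\frac12\le\kappa\le2$ up to time $t$. Use $M\lesssim E^2d^{1+2\beta}$ for $d\le\min(L,1)$ and $M\le M_\infty$ otherwise. This gives $\sup M/d+\int_0^{\pi/2}M/d^2\lesssim\varepsilon_p$, so $A,c\ge\frac12$. Then \eqref{rays} and \eqref{Lpcoeff} yield
\[
|\log\kappa|\lesssim\varepsilon_p,\qquad W^*\le|W(0,\cdot)|+C\varepsilon_p\mathcal MW^* .
\]
Since $\mathcal M$ is bounded on $L^p$, this improves both assumptions. Part (a) and Lemma \ref{lwp} continue the solution to time $L$.
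\end{proof}

Since $M_\infty\lesssim E^2$, \textbf{Main Theorem 2} follows from (b) with $L=\varepsilon_p/(2E^2)$.

\begin{corollary}\label{ball}
Let $H\in\cX$ and $0<x_1\le\frac12$. If $x_1^\beta\|H_x\|_{L^p(-x_1,x_1)}$ is below a constant depending only on $p$, then the data on the ball $\{x\le x_1\}$ have a regular development in which the incoming ray from $x_1$ reaches the centre.
\end{corollary}
\begin{proof}
Let $E=\|H_x\|_{L^p(-x_1,x_1)}$. Extend $H-H(0)$ from $[-x_1,x_1]$ to $H^\sharp\in C^{1,1}[-2x_1,2x_1]$ with $\|H^\sharp_x\|_{L^p}\le2E$. Solve $F''+F=H^\sharp$ with $F(0)=F'(0)=0$. Then $|F^{(k)}|\lesssim Ex_1^{\beta+2-k}$ for $k\le2$. Take a standard cutoff $\zeta$, equal to $1$ on $[-x_1,x_1]$ and supported in $(-2x_1,2x_1)$. The antiperiodic extension of $\tilde H=(\zeta F)''+\zeta F$ lies in $\cX$, and $\|\tilde H_x\|_{L^p}\lesssim E$. On the ball it has the same data as $H$, up to a constant added to $\phi$. Moreover $\tilde Z=0$ where $d\ge2x_1$, so $\tilde M_\infty\lesssim E^2x_1^{1+2\beta}$. Apply Lemma \ref{Lp}(b) with $L=2x_1$.
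\end{proof}

\subsection{A Criterion for Trapped Spheres}
We need a variant of Christodoulou's criterion \cite{Ch91}.

\begin{lemma}\label{trap}
Let $H$ and $x_1$ be as in Corollary \ref{ball}, and let $x_1<x_2\le\frac12$. Put $r_i=\tan x_i$ and $\ell=r_2-r_1$. If $\ell<r_1$ and
\begin{equation}\label{criterion}
\int_{x_1}^{x_2}AZ^2\,dx>2\ell\Big(3+\log\frac{r_2}\ell\Big),
\end{equation}
then the data on $\{x\le x_2\}$ have a development containing a trapped sphere.
\end{lemma}
\begin{proof}
Write $g=-\Omega^2du\,dv+r^2g_{\mathbb S^2}$, with $v=-u=r$ on the initial slice. There $r_v=-r_u=\frac12$. Put $k=-\Omega^2/(4r_u)$ and $f=1+r^2-M/r$. The standard double null form of \eqref{ESF} gives
\begin{gather*}
r_v=kf,\qquad (\log k)_u=r\phi_u^2/r_u,\qquad M_v=r^2\phi_v^2/k,\qquad (r\phi_v)_u=-r_v\phi_u,\\
r_{uv}=kr_u\Big(2r+\frac M{r^2}\Big),\qquad (\log\Omega)_{uv}=\frac{\Omega^2+4r_ur_v}{4r^2}-\phi_u\phi_v .
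\end{gather*}
By Corollary \ref{ball}, the ray $v=r_1$ has a point $u=u_*$ where $r=\ell$, and $M\ge0$ along it. We solve in the region $\{r_1\le v\le r_2,\ -v\le u\le u_*\}$, with data on this ray and on the slice. Raychaudhuri's equation keeps $r_u<0$, so $r\le r_2<1$.

The solution of this semilinear system in $1+1$ dimensions continues as long as $r$ stays away from zero. Indeed, $k$ decreases in $u$. The identity $(rr_u)_v=(rr_v)_u=kr_u(1+3r^2)$ then bounds $r_u$, $\Omega$ and $r_v$. The linear equation for $\phi$ bounds $\phi_u$ and $\phi_v$, and the last equation bounds $\log\Omega$ and its derivatives.

Suppose that no sphere is trapped, so that $r_v\ge0$. Then $r\ge\ell$, and the solution exists in the whole region. Since $M_v\ge0$ we have $M\ge0$. Hence $r_{uv}\le0$, $r_v\le\frac12$ and $0\le f\le2$. Completing the square,
\[
M_{uv}=\frac{(r^2\phi_u\phi_v)^2-2r_v|r_u|\,r^2\phi_u\phi_v}{k\,r|r_u|}\ge-\frac{fr_v|r_u|}r\ge\frac{r_u}r .
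\]
On the slice $f=A(1+r^2)$ and $2r\phi_v=Z/(1+r^2)$, so $M_v\,dv=\frac12AZ^2dx$. Integrating in $u$ and then in $v$,
\[
M(u_*,r_2)\ge\frac12\int_{x_1}^{x_2}AZ^2dx-\ell\log\frac{r_2}\ell>3\ell .
\]
But $r(u_*,r_2)\le\frac32\ell$, so $f\ge0$ forces $M\le2r\le3\ell$ there. This is a contradiction.
\end{proof}

\section{Initial Data}\label{sec:data}

Fix $\nu=\frac1{100}$ and $\gamma=\frac\nu4$. Fix $\psi\in C_c^\infty(-1,-\frac12)$ with $\psi(y)=y^3$ on $[-0.8,-0.7]$. The remaining parameters are chosen in this order:
\[
\eta\ll1,\qquad \alpha\ll\eta,\qquad R\gg1,\qquad N\ge2\ \text{arbitrary},\qquad \delta_1\ll1,\qquad \lambda>0 .
\]
Each may depend on the preceding ones. \emph{From now on, constants $C$ and implicit constants depend on none of them, unless we say so.}

Put $\delta_*=\delta_1/R$, and define the height function
\[
h(\delta)=\begin{cases}\lambda\delta^\alpha,&\delta_1\le\delta\le\frac\pi2,\\ \lambda\delta_1^\alpha(\delta_1/\delta)^\gamma,&\delta_*\le\delta\le\delta_1,\\ \lambda\delta_1^\alpha R^\gamma(\delta/\delta_*)^\gamma,&0<\delta\le\delta_* .\end{cases}
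\]
Note that $|\delta h'/h|\le\gamma$. Let $\mathcal D$ consist of the numbers $2^{-k}$ in $[\frac{\delta_1}4,\frac12]$, which are the widths in the \emph{train}, and of $\delta_*$, the width of the \emph{last pulse}. On $[-\frac\pi2,\frac\pi2]$ set
\[
F(x)=\sum_{\delta\in\mathcal D}h(\delta)\,\delta^2\,\psi\Big(\frac{x-1}\delta\Big),\qquad H_0=F''+F .
\]
The summands have disjoint supports, and the antiperiodic extension of $H_0$ lies in $\cX$. By \eqref{defZ} the data are
\begin{equation}\label{data}
\phi_0=\tfrac12(F+F'\cot x),\qquad \Pi_0=\tfrac12r^{-2}(rF'-F)' ,
\end{equation}
and they belong to $C_c^\infty(\frac12,1)$. The function $W_0(y)=H_0'(1+y)$ satisfies
\begin{align}
&\delta|W_0(\pm\delta)|+|H_0(1\pm\delta)|\lesssim h(\delta)&&\text{for }0<\delta\le\tfrac\pi2,\label{upper}\\
&W_0\ge h(\delta)/\delta&&\text{on }[-0.8\delta,-0.7\delta],\ \delta\in\mathcal D,\label{lower}\\
&W_0=0&&\text{on }[0,\tfrac\pi2]\cup[-\tfrac{\delta_1}8,-\delta_*].\label{gaps}
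\end{align}

\begin{remark}[Relaxation]
The bootstrap argument uses only \eqref{upper}. This bound does not see that the data vanish behind the last pulse and just ahead of it. We return to \eqref{gaps} after the bootstrap is closed.
\end{remark}

\section{A priori Estimates}\label{sec:apriori}

We now normalize time by $c(t,\xi(t))=1$, where $\xi(t)=X(t,0)$. Thus $\xi=1-t$, and this ray meets the centre at the times $t_n=1+(n-1)\pi$. Let $\tau_n(y)$ be the time at which $X(\cdot,y)=-(n-1)\pi$. Set
\[
T=\tau_N(-\delta_1),\qquad I_n=[t_n-\tfrac\pi2,t_n+\tfrac\pi2]\cap[0,T],\qquad \sigma=d(\xi).
\]
We call $I_n$ the $n$-th passage. On it $\sigma=|t-t_n|$. For $0<\delta\le\frac\pi2$ define the following functions of $(t,\delta)$:
\[
X_\pm=X(t,\pm\delta),\qquad z=\xi-X_-,\qquad w=z+\sigma,\qquad K=\frac z\delta,\qquad a=\frac{h(\delta)}K .
\]
One should think of $z$ and $a$ as the current width and height of the pulse of initial width $\delta$. Finally, let
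\[
j_n(\delta)=\sup_{t\in I_n}a^2\Big(\frac zw\Big)^{1/2},\qquad J(\delta)=\sum_{n=1}^Nj_n(\delta).
\]

\begin{MAE}
Suppose that the solution is regular on $[0,T]$ and that
\begin{equation}\label{admissible}
\sup_\delta J(\delta)\le\eta,\qquad a(T,\delta_1)^2\le\alpha .
\end{equation}
Then, for $0\le t\le T$ and $0<\delta\le\frac\pi2$,
\begin{gather}
\Big|\log\frac{\kappa(t,\pm\delta)}{K(t,\delta)}\Big|+\frac\delta{h(\delta)}\big|W(t,\pm\delta)-W_0(\pm\delta)\big|\lesssim J(\delta),\label{shape}\\
N\lambda^2+\sup_\delta J(\delta)\lesssim\alpha .\label{Jsmall}
\end{gather}
\end{MAE}

\subsection{Bootstrap Argument}
Let $D=H(t,X_+)-H(t,X_-)$ and $D_0=D|_{t=0}$. Assume that on some interval $[0,t']\subset[0,T]$, for all $\delta$,
\begin{equation}\label{boot}
\Big|\log\frac{\kappa(t,\pm\delta)}K\Big|\le\gamma,\qquad \delta\,|W-W_0|(t,\pm\delta)\le h(\delta),\qquad |KD-D_0|\le h(\delta).
\end{equation}
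The left sides vanish at $t=0$. The best constants in these inequalities are continuous in $t'$, because $\kappa$ and $W$ are continuous and $\delta/h(\delta)$ is bounded. So it suffices to improve \eqref{boot}.

By \eqref{boot}, $\delta\partial_\delta\log z=\kappa(t,-\delta)/K$ lies between $e^{-\gamma}$ and $e^\gamma$, and $(X_+-\xi)/z$ lies between $e^{-2\gamma}$ and $e^{2\gamma}$. Since $X_+-X_-=\pi$ for $\delta=\frac\pi2$, it follows that
\begin{equation}\label{zsize}
|z(t,\tfrac\pi2)-\tfrac\pi2|\le0.01,\qquad z(t,\tfrac14)\le0.3,\qquad d(X_\pm-\xi)\approx z .
\end{equation}
At a fixed time define $\fa$ by $\fa(z(t,\delta))=a(t,\delta)$, and let it be constant beyond $z(t,\frac\pi2)$. Then
\begin{gather}
\fa(l)\le\max(l/l',l'/l)^\nu\,\fa(l'),\qquad \fa(l)^2\lesssim\eta\quad\text{for }l\ge\sigma,\label{slow}\\
l\,|H_x(\xi\pm l)|+|H(\xi+l)-H(\xi-l)|\lesssim\fa(l)\quad\text{for }0<l\le\tfrac\pi2 .\label{envelope}
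\end{gather}
The first part of \eqref{slow} follows from $a=h\delta/z$, and the second from $J\le\eta$. The derivative bound in \eqref{envelope} follows from $H_x=W/\kappa^2$, \eqref{upper} and \eqref{boot}. The other bound follows from $|D|\lesssim a$, after moving the endpoints with the derivative bound.

\subsection{Preliminary Estimates}
Fix a time with $\sigma>0$ and put
\[
\omega=d(x)+\sigma,\qquad \Theta=\frac\omega{|d(x)-\sigma|}.
\]
Note that $|d(x)-\sigma|=\min(d(x-\xi),d(x+\xi))$.

\begin{lemma}\label{fixed}
We have $A\ge\frac12$, $1\lesssim c\lesssim(\omega/\sigma)^\nu$, and
\begin{gather*}
\sqrt P\lesssim\fa(\omega)\frac d\omega\,\Theta^\nu,\qquad M\lesssim\fa(\omega)^2\frac{d^3}{\omega^2},\\
|c_x|\lesssim c\,\frac{\fa(\omega)^2}\omega,\qquad |c_{xx}|\lesssim c\,\frac{\fa(\omega)^2}{\omega^2}\Theta^{2\nu},\qquad |G|\lesssim c\,\frac{\fa(\omega)^3}{\omega^2}\Theta^{3\nu}.
\end{gather*}
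\end{lemma}
\begin{proof}
We may assume $|x|,|\xi|\le\frac\pi2$. Integrate \eqref{envelope} out to distance $l$ on each side of $\xi$. For $0<|l_1|,|l_2|\le l\le\frac\pi2$ this gives
\begin{equation}\label{osc}
|H(\xi+l_1)-H(\xi+l_2)|\lesssim\fa(l)\big((l/|l_1|)^\nu+(l/|l_2|)^\nu\big).
\end{equation}
With $l=\frac\pi2$ and antiperiodicity we also get $|H(x)|\lesssim\fa(1)\,d(x-\xi)^{-\nu}$.

We bound $P$ in three cases. If $d\le\sigma/2$, then $|H_x|\lesssim\fa(\sigma)/\sigma$ on $[-d,d]$, and we use \eqref{Znear}. If $d\ge\sigma/2$ and $\omega\le\frac\pi4$, we use \eqref{Znear} and \eqref{osc} with $l=\omega$. Otherwise $d\ge\frac\pi{12}$, and we use \eqref{Zfar}. Here the mean of $d(\cdot-\xi)^{-\nu}$ over $[d,\pi-d]$ is $O(|d-\sigma|^{-\nu})$. This holds pointwise if the interval is shorter than $\frac12|d-\sigma|$, and by integration if it is longer.

The bound for $M$ follows from $M\le\int_0^dP$ and \eqref{slow}. It gives $1-A\lesssim M/d\lesssim\eta$. The last three bounds now follow from \eqref{coeff}. Finally $c=1$ where $d=\sigma$, so integrating the bound for $c_x/c$ gives $|\log c|\lesssim\eta(1+\log(\omega/\sigma))$. Since $c$ increases with $d$, both bounds for $c$ follow.
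\end{proof}

\subsection{Estimates along Rays}
Fix $\delta$. Let $b=c_x(t,\xi)$, and let $\bar b$ be the mean of $c_x$ over $[X_-,\xi]$. Then
\begin{equation}\label{Kdot}
\partial_t\log K=\partial_t\log z=-\bar b .
\end{equation}
All errors will be bounded by
\[
\cE=\frac{a^2}w\Big(\frac zw\Big)^{3/4}\Sigma,\qquad \Sigma=\Big(\frac w\sigma\Big)^{1/2}+\sum_\pm\Big(\frac w{d(X_\pm+\xi)}\Big)^{1/2}.
\]

\begin{lemma}\label{errors}
We have $|\bar b|\lesssim\eta(w\sigma)^{-1/2}$ and
\[
|c_x(X_\pm)-\bar b|+\frac za|G(X_\pm)|+\frac1a|\partial_tD-\bar bD|\lesssim\cE .
\]
Moreover, $|b-\bar b|\lesssim\cE$ if $z\le2\sigma$, and $|\bar b|\lesssim\cE$ if $\sigma\le2z$.
\end{lemma}
\begin{proof}
By \eqref{slow}, $\fa(w)\le a(w/z)^\nu$. At the points $X_\pm$ we have $\omega\approx w$ and $\Theta\lesssim w/z+w/d(X_\pm+\xi)$, by \eqref{zsize}. Hence $c\,\Theta^{3\nu}\lesssim(w/z)^{3\nu}\Sigma$ there, and Lemma \ref{fixed} gives the bound for $G(X_\pm)$.

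\emph{Case $z\le2\sigma$.} On $[X_-,X_+]$ we have $\omega\approx\sigma\approx w$ and $c\approx1$. In particular $|\bar b|\lesssim\fa(w)^2/w\lesssim\eta/w$. For $k\le3$, the integral of $\Theta^{k\nu}$ over a subinterval of length $l$ is $O(w(l/w)^{1-k\nu})$. Therefore, on $[X_-,X_+]$,
\[
|c_x(x)-b|\lesssim\frac{\fa(w)^2}w\Big(\frac{|x-\xi|}w\Big)^{1-2\nu},\qquad \int_{X_-}^{X_+}|G|\lesssim\frac{\fa(w)^3}w\Big(\frac zw\Big)^{1-3\nu}.
\]
This bounds $c_x(X_\pm)-\bar b$ and $b-\bar b$. By \eqref{rays},
\[
\partial_tD-\bar bD=\int_{X_-}^{X_+}\big(G+(c_x-b)H_x\big)\,dx+(b-\bar b)D .
\]
By \eqref{slow}, \eqref{envelope} and $|D|\lesssim a$, each term is $O(a^3w^{-1}(z/w)^{1-6\nu})$.

\emph{Case $\sigma\le2z$.} Now $w\approx z$, and no cancellation is needed. Integrating the bound for $c_x$ between the radii $\sigma$ and $d(X_-)\lesssim w$ gives
\[
z|\bar b|=|c(X_-)-1|\lesssim\fa(w)^2(w/\sigma)^{3\nu}.
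\]
This proves both bounds for $\bar b$. Lemma \ref{fixed} gives $|c_x|\lesssim\cE$ and $|c_xZ|\lesssim a\cE$ at $X_\pm$, and the rest follows from \eqref{rays}.
\end{proof}

\begin{lemma}\label{integral}
We have $\int_{I_n\cap[0,t']}\cE\,dt\lesssim j_n(\delta)$.
\end{lemma}
\begin{proof}
Treat the two sides of $t_n$ separately, and let $q=\sigma/z$, so that $w/z=1+q$. By Lemma \ref{errors}, $|\bar b|\le\frac1{2\sigma}$. So $q$ is monotone with $|\partial_t\log q|\ge\frac1{2\sigma}$, and by \eqref{Kdot}
\begin{equation}\label{zq}
|\partial_t\log z|\lesssim\eta\,\frac{|\partial_tq|}{\sqrt{q(1+q)}} .
\end{equation}
Consider the time interval on which $2^k\le1+q\le2^{k+1}$, where $k\ge0$. By \eqref{zq}, $z$ and $w$ are constant on it up to a bounded factor, and its length is $O(w)$. The functions $X_\pm+\xi$ decrease with speed at least $1$ and meet $\pi\mathbb Z$ a bounded number of times in a passage. Hence the integral of $\Sigma$ over this interval is $O(w)$. Since $\cE\le j_n\,w^{-1}(1+q)^{-1/4}\Sigma$, the interval contributes $O(2^{-k/4}j_n)$. Sum over $k$.
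\end{proof}

\subsection{End of the Bootstrap Argument}
By \eqref{rays}, \eqref{Kdot} and Lemma \ref{errors}, at $y=\pm\delta$,
\[
\Big|\partial_t\log\frac\kappa K\Big|\lesssim\cE,\qquad |\partial_tW|\lesssim K^2\frac az\cE=\frac h\delta\cE,\qquad |\partial_t(KD)|\lesssim Ka\cE=h\cE .
\]
By Lemma \ref{integral}, the constants $\gamma,1,1$ in \eqref{boot} improve to $CJ(\delta)\le C\eta$. For small $\eta$ this closes the bootstrap on $[0,T]$ and proves \eqref{shape}. It also gives
\begin{equation}\label{Kslow}
|\delta\partial_\delta\log K|\le C\eta\le\gamma/2 .
\end{equation}

\subsection{The Blueshift and the Wake}
Let $\delta_1\le\delta\le\frac14$ and $s=\log\frac1\delta$. By \eqref{zsize}, $\tau_n(-\delta)\in I_n$ for $n\le N$, and $\tau_n(\delta)\in I_n$ for $n<N$. Put $a_n(\delta)=a(\tau_n(-\delta),\delta)$. At time $\tau_n(-\delta)$ we have $q=1$, so \eqref{zq} gives $a^2\lesssim a_n^2(1+q)^{C\eta}$ on all of $I_n$. Therefore
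\begin{equation}\label{jn}
j_n(\delta)\approx a_n(\delta)^2 .
\end{equation}
In $I_n$ we have $b\ge0$ before $t_n$ and $b\le0$ after $t_n$. The blueshift and the redshift in the $n$-th passage are
\[
S_n=\int_{\tau_n(-1/4)}^{\tau_n(-\delta)}b\,dt\quad(n\le N),\qquad S_n^+=\int_{\tau_n(\delta)}^{\tau_n(1/4)}|b|\,dt\quad(n<N).
\]
Both vanish at $\delta=\frac14$. Put $B_n=\sum_{m\le n}S_m-\sum_{m<n}S_m^+$.

\begin{lemma}\label{blue}
We have
\[
\partial_sS_n\approx a_n^2,\qquad 0\le\partial_sS_n^+\lesssim\eta^2a_n^2,\qquad a_n\approx h\,e^{B_n}.
\]
\end{lemma}
\begin{proof}
We have $\partial_y\tau_n=\kappa/c$, and $c\approx1$ at the centre. At the times $\tau_n(\pm\delta)$ we have $\delta\kappa(t,\pm\delta)\approx z\approx\sigma$ and $\sigma\le\frac13$. So, by \eqref{constraints}, $\partial_sS_n$ and $\partial_sS_n^+$ are comparable to $\sigma|b|\approx M(t,\sigma)/\sigma$, taken at $t=\tau_n(-\delta)$ and $t=\tau_n(\delta)$ respectively. In each case we translate by a multiple of $\pi$ so that the ray in question is at $x=0$.

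Let $t=\tau_n(-\delta)$, so that $\xi=\sigma=z$. Lemma \ref{fixed} gives $M(\sigma)\lesssim\sigma a_n^2$. For the converse, choose $\delta'\in\mathcal D$ with $\frac\delta4<\delta'\le\frac\delta2$. The rays with labels in $[-0.8\delta',-0.7\delta']$ fill an interval $I\subset[\frac\sigma2,\sigma]$ of length comparable to $\sigma$. By \eqref{lower} and \eqref{shape}, $|H_x|\gtrsim a_n/\sigma$ on $I$. By \eqref{ZH}, the oscillation of $H-Z$ on $I$ is $O((\sigma^{-1}\int_IP)^{1/2})$. Since $Z^2\le2P$ and $A\ge\frac12$,
\[
\sigma a_n^2\lesssim\inf_{k\in\mathbb R}\int_I|H-k|^2\lesssim\int_IP\lesssim M(\sigma).
\]

Let $t=\tau_n(\delta)$, so that $\xi=-\sigma$. Every ray in $[-\sigma,\sigma]$ now has its label in $[0,\frac\pi2]$, where $W_0=0$. So \eqref{shape} improves \eqref{envelope} to $l|H_x(\xi+l)|\lesssim\eta\,\fa(l)$ for $0<l\le2\sigma$. By \eqref{Znear}, $|Z(\xi+l)|\lesssim\eta\,\fa(\sigma)(\sigma/l)^\nu$ for these $l$. Hence $M(\sigma)/\sigma\lesssim\eta^2\fa(\sigma)^2\lesssim\eta^2j_n$, and we use \eqref{jn}.

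For the last claim, \eqref{Kdot} gives $\log(a_n/h)=\int_0^{\tau_n(-\delta)}\bar b\,dt$. In the windows $[\tau_m(-\delta),\tau_m(\delta)]$ we have $\sigma\le2z$, and outside them $z\le2\sigma$. By Lemmas \ref{errors} and \ref{integral}, we may replace $\bar b$ by $0$ in the windows and by $b$ outside, at a total cost $O(J(\delta))$. Outside the larger windows belonging to $\delta=\frac14$ we have $\sigma\approx1$, so $|b|\lesssim j_m(\frac14)$ on that part of $I_m$. These times contribute $O(J(\frac14))$. What remains is $B_n$. Thus $\log(a_n/h)=B_n+O(\eta)$.
\end{proof}

\subsection{The Riccati Inequality}
It remains to prove \eqref{Jsmall}. For $\delta\ge\frac14$ we have $K\approx1$ and $z\approx w$. Hence
\begin{equation}\label{outer}
J(\delta)\approx N\lambda^2\quad\text{for }\delta\ge\tfrac14,\qquad\text{and in particular}\quad N\lambda^2\lesssim\eta .
\end{equation}

\emph{The first $N-1$ passages.} Let $n<N$. By Lemma \ref{blue}, $S_n^+\le C\eta^2S_n$ and
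\[
e^{-2S_{n+1}}\partial_sS_{n+1}\approx h^2e^{2B_n-2S_n^+}\gtrsim e^{-C\eta^2S_n}\partial_sS_n .
\]
The integral of the left side in $s$ is at most $\frac12$. So $\int_0^{S_n(\delta_1)}e^{-C\eta^2S}dS\lesssim1$. For small $\eta$ this forces $S_n(\delta_1)\le C$, and therefore $j_n(\delta_1)\lesssim\lambda^2\delta_1^{2\alpha}e^{CN}$.

\emph{Scales $\delta\le\delta_1$.} By \eqref{Kslow} and the definition of $h$,
\[
a(t,\delta)\le\min(R,\delta_1/\delta)^{2\gamma}\,a(t,\delta_1),\qquad z(t,\delta)\le(\delta/\delta_1)^{1-\gamma}z(t,\delta_1).
\]
Since $z/w$ increases with $\delta$, it follows that $\sum_{n<N}j_n(\delta)\le CR\,\delta_1^{2\alpha}e^{CN}$. We fix $\delta_1$, depending on $\alpha,R,N$ but not on $\lambda$, so that this is at most $\alpha/R$. On $I_N$ we have $\sigma\ge z(t,\delta_1)$ by the definition of $T$, so $w\approx\sigma$. Thus $j_N(\delta)\lesssim(\delta/\delta_1)^{1/4}j_N(\delta_1)$. By \eqref{jn} and \eqref{admissible}, $j_N(\delta_1)\lesssim\alpha$. Altogether,
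\begin{equation}\label{Jinner}
J(\delta)\lesssim\alpha\big((\delta/\delta_1)^{1/4}+R^{-1}\big)\qquad\text{for }\delta\le\delta_1 .
\end{equation}

\emph{Scales $\delta_1\le\delta\le\frac14$.} Let $\hat J=\sum_{n\le N}h^2e^{2B_n}$, so that $\hat J\approx J$. For small $\eta$, Lemma \ref{blue} gives $\partial_sB_n\gtrsim\sum_{m\le n}h^2e^{2B_m}$. Since $\partial_s\log h=-\alpha$,
\[
\partial_s\hat J\ge C^{-1}\hat J^2-2\alpha\hat J .
\]
If $\hat J$ exceeds $2C\alpha$ at some $s$, it therefore increases from there until $\delta=\delta_1$. Hence $\hat J\le\max(2C\alpha,\hat J(\delta_1))\lesssim\alpha$, by \eqref{Jinner}. Together with \eqref{outer} and \eqref{Jinner}, this proves \eqref{Jsmall} and completes the proof of the \textbf{Main A priori Estimates}.

\section{Formation of a Trapped Sphere}\label{sec:collapse}

\subsection{Choice of the Amplitude}
Fix all parameters except $\lambda$. Call $\lambda$ \emph{admissible} if the solution is regular on $[0,T]$ and \eqref{admissible} holds. Small $\lambda$ are admissible: Lemma \ref{Lp}(b) with $L=2\pi N$ gives existence beyond $T$, with $a\le2h$. By \eqref{Jsmall}, every admissible $\lambda$ satisfies $N\lambda^2\lesssim\alpha$, and also $\sup J\le\eta/2$ because $\alpha\ll\eta$. Since $1\le c(t,\frac\pi2)\lesssim\sigma^{-\nu}$, the final slice lies at boundary time
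\begin{equation}\label{time}
\int_0^Tc(t,\tfrac\pi2)\,dt\approx N .
\end{equation}
Let $\lambda_N$ be the supremum of the admissible amplitudes.

\begin{lemma}
The amplitude $\lambda_N$ is admissible, and for it $a(T,\delta_1)^2=\alpha$.
\end{lemma}
\begin{proof}
In this proof constants may depend on all parameters except $\lambda$. For admissible $\lambda$, \eqref{Kslow} gives $a\le C\delta^{\gamma/2}$, and so $\fa(l)\le Cl^{\gamma/4}$. By \eqref{envelope}, $\|H_x\|_{L^p}\le C$ for some fixed $p>1$. By \eqref{time} and Lemmas \ref{Lp}(a) and \ref{lwp}, these solutions extend for a fixed boundary time beyond their final slices, with uniform $C^{1,1}$ bounds.

Take admissible amplitudes tending to $\lambda_N$ for which the times \eqref{time} converge. The solutions converge in $C^1$ to the solution with amplitude $\lambda_N$. Then $X$, $\kappa$, $T$ and each $J(\delta)$ converge, so $\lambda_N$ is admissible.

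By Lemma \ref{lwp}, for $\lambda$ near $\lambda_N$ the solution exists up to $T$, and $T$ and $K$ depend continuously on $\lambda$, uniformly in $\delta$. Moreover $J(\delta)\le Ch(\delta)^2\to0$ as $\delta\to0$. Hence $\sup_\delta J$ and $a(T,\delta_1)$ are continuous at $\lambda_N$. If $a(T,\delta_1)^2<\alpha$, slightly larger amplitudes would be admissible, which is impossible.
\end{proof}

\subsection{The Final Slice}
Take $\lambda=\lambda_N$ and $t=T$, and translate by a multiple of $\pi$ so that $X(T,-\delta_1)=0$. Then $\xi=\sigma=z(T,\delta_1)\le0.3$ and $\fa(\sigma)=\sqrt\alpha$. The last pulse lies between
\[
x_1=\sigma-z_*\quad\text{and}\quad x_2=\sigma,\qquad\text{where } z_*=z(T,\delta_*).
\]
By \eqref{Kslow},
\begin{equation}\label{last}
R^{-2}\le z_*/\sigma\le R^{-1/2},\qquad a_*:=a(T,\delta_*)\ge R^{\gamma/2}\sqrt\alpha .
\end{equation}

\emph{The inner ball is small.} A point of $[-x_1,x_1]$ has the form $\xi-z(T,\delta)$ with $\delta\ge\delta_*$ and $z\le2\sigma$. We claim that at this point
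\[
|H_x|\lesssim\frac{\sqrt\alpha}z\Big(\frac z\sigma\Big)^{1/5}.
\]
If $\delta\ge\delta_1/8$, then $z\approx\sigma$ and this is \eqref{envelope}. Otherwise $W_0(-\delta)=0$ by \eqref{gaps}. Then \eqref{shape}, \eqref{Jinner} and \eqref{slow} give
\[
z|H_x|\lesssim J(\delta)\,\fa(z)\lesssim(\delta/\delta_1)^{1/4}\sqrt\alpha\,(\sigma/z)^\nu ,
\]
and the claim follows from \eqref{Kslow}. With $p=\frac87$ and $\beta=\frac18$ we obtain $x_1^\beta\|H_x\|_{L^p(-x_1,x_1)}\lesssim\sqrt\alpha$, with a constant independent of $R$. So Corollary \ref{ball} applies if $\alpha$ is small.

\emph{The last pulse is large.} The rays with labels in $[-0.8\delta_*,-0.7\delta_*]$ fill an interval $I\subset[x_1,x_2]$. Its length and its distance from $\xi$ are comparable to $z_*$. By \eqref{lower} and \eqref{shape}, $|H_x|\gtrsim a_*/z_*$ on $I$. By \eqref{ZH} and Lemma \ref{fixed}, on $I$,
\[
|(Z-H)_x|\lesssim\frac{\sqrt\alpha}\sigma\Big(\frac\sigma{z_*}\Big)^\nu\le\frac{\sqrt\alpha}{z_*} .
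\]
For large $R$, \eqref{last} thus gives $|Z_x|\gtrsim a_*/z_*$ on $I$, and so
\[
\int_{x_1}^{x_2}AZ^2\,dx\gtrsim a_*^2z_*\ge\alpha R^\gamma z_* .
\]
In Lemma \ref{trap} we have $\ell\approx z_*$, $\ell<r_1$ and $\log(r_2/\ell)\lesssim\log R$. We choose $R$, depending only on $\alpha$, with $\alpha R^\gamma\gg\log R$. Then \eqref{criterion} holds, and a trapped sphere forms.

\subsection{Proof of Main Theorem 1}
Assertion (2) has just been proved, with $T_N$ given by \eqref{time}. The parameters $\eta,\alpha,R$ do not depend on $N$, and $\lambda_N\lesssim N^{-1/2}$ by \eqref{Jsmall}. For $\delta\in\mathcal D$ we have $h(\delta)\le R\lambda_N\delta^\alpha$. By \eqref{data} and scaling, the pulse of width $\delta$ therefore has size
\[
O(R\lambda_N),\qquad O(R\lambda_N\delta^{\alpha-1+1/p}),\qquad O(R\lambda_N\delta^{\alpha+3/2-s})
\]
in $C^{1,\alpha}\times C^{0,\alpha}$, in $\|\cdot\|_p$, and in $H^s\times H^{s-1}$ for $s\ge1$, respectively. The first bound passes to the sum because the pulses are supported in disjoint intervals. The other two are summable over $\mathcal D$, uniformly in $N$, when $p<\frac1{1-\alpha}$ and $s<\frac32+\alpha$. This proves (1) and completes the proof of \textbf{Main Theorem 1}.

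\end{document}
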